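\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{#1}}\ }

\begin{document}
\title{Flat points and persistent singularities\\ in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We determine how flat the free boundary of the two-phase Stefan problem must be at a point in order to be smooth there, when nothing is assumed about the heat fluxes. A deviation $\eps_0r/|\log r|$ from a space-time hyperplane at distance $r$ is sufficient, and a deviation $Cr/|\log r|$ is not. The counterexample is a singularity that forms from an analytic interface and then persists. In particular, unlike in the one-phase problem, the free boundary need not be smooth for almost every time. For example, three parallel planes carrying a cubic temperature evolve into an interface that is singular at all large times.

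\section{Introduction}

This paper concerns weak solutions, in dimension $n\ge2$, of the two-phase Stefan problem
\begin{equation}\label{stefan}
\p_t(c^+u^+-c^-u^-+\chi)=\Delta u+f,\qquad \one_{\{u>0\}}\le\chi\le\one_{\{u\ge0\}}.
\end{equation}
Here $u^\pm=\max\{\pm u,0\}$, the constants $c^\pm>0$ are the inverse diffusivities, and $f$ is a bounded source. The conductivities have been absorbed into $u$. Where the free boundary $\Gamma_t=\p\{u(\cdot,t)>0\}$ is smooth, the positive phase expands with normal speed $|\nabla u^+|-|\nabla u^-|$.

For $f=0$, Athanasopoulos, Caffarelli and Salsa proved that Lipschitz free boundaries are $C^1$ under a nondegeneracy condition \cite{ACS2}. They also treated solutions that are almost monotone in a wide cone of directions \cite{ACS3}; see \cite{CS,FS} for related results. Koch \cite{Koch} passed from $C^1$ to $C^\infty$. All these flatness results require either a graph structure or smallness relative to the size of the temperature.

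Motivated by \cite[Open problem 7]{Salsa} and by the one-phase theory of De Silva, Forcillo and Savin \cite{DFS}, Ferrari, Giovagnoli and Jesus \cite{FGJ} recently studied the transmission problem that linearizes \eqref{stefan} when both fluxes are nonvanishing and comparable. In \cite[Section 2]{FGJ} they leave open the characterization of flat free boundaries in general.

Our first result is such a characterization at points separating two nontrivial phases. Regular points are defined in Definition \ref{def:reg}. Near them, the free boundary is $C^1$ in space-time and $C^{1,\beta}$ in space, and both fluxes are continuous and positive. Throughout, $\rho:=|x|+|t|$.

\begin{Theorem}\label{thm:flat}
There is $\eps_0=\eps_0(n,c^\pm)>0$ with the following property. Let $u$ be a weak solution of \eqref{stefan} near the origin. Suppose that for some unit vector $\nu$, some $V\in\R$ and all small $\rho$,
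\begin{equation}\label{H}
\pm u(x,t)>0\quad\text{whenever}\quad \pm(x\cdot\nu-Vt)>\eps_0\frac{\rho}{|\log\rho|}.
\end{equation}
If $f\not\equiv0$, suppose also that, for both signs,
\begin{equation}\label{N}
\limsup_{r\to0}\ r^{-3/2}\sup_{B_r}u^\pm(\cdot,0)>0 .
\end{equation}
Then the origin is a regular point. If $f\equiv0$, the free boundary is $C^\infty$ near it.
\end{Theorem}

For $f\equiv0$, the hypothesis involves only the sign of $u$, at a single point, and it is clearly necessary. For $f\not\equiv0$, condition \eqref{N} is much weaker than linear growth. No graph property and no bound on the ratio of the two phases is assumed.

The next two results concern the standard model $c^\pm=1$, $f=0$. For the one-phase problem, Figalli, Ros-Oton and Serra \cite{FRS} proved that the singular set has parabolic Hausdorff dimension at most $n-1$, and that in $\R^3$ the free boundary is smooth for almost every time. Both statements fail with two phases.

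\begin{Theorem}\label{thm:cubic}
Let $c^\pm=1$, $f=0$, and let $u$ be the weak solution in $B_1\times(0,\infty)$ with initial and boundary temperature
\[
g(x)=x_n^3-\frac{x_n}{n+2}.
\]
The initial free boundary consists of three parallel hyperplanes, and $\{u(\cdot,t)=0\}$ has empty interior for all $t$. For every $t\ge n+2$, the set $\Gamma_t$ contains an $(n-2)$-dimensional sphere, at no point of which it is a topological hypersurface. The singular set has parabolic Hausdorff dimension at least $n$.
\end{Theorem}

Singularities of this kind can be flat. They show that the modulus in \eqref{H} is optimal.

\begin{Theorem}\label{thm:sharp}
Let $n=2$, $c^\pm=1$, $f=0$. There is a weak solution in $(\R/2\pi\mathbb Z)\times(-1,1)\times(0,\infty)$, with constant temperature on each boundary line, whose initial free boundary consists of three disjoint analytic curves. The initial temperature is analytic, with nonzero gradient, up to each side of these curves. Moreover, there are an open interval $J$ and an increasing function $X:J\to(0,\pi)$ such that:
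\begin{itemize}
\item[(i)] for every $t\in J$, $\Gamma_t$ is not a topological curve near $(X(t),0)$;
\item[(ii)] for almost every $t_0\in J$ there is $C$ such that, after moving $(X(t_0),0,t_0)$ to the origin, for small $\rho$,
\[
\pm u>0\ \text{ whenever }\ \pm x_2>C\frac{\rho}{|\log\rho|},\qquad\quad |u|\le C\frac{\rho}{|\log\rho|}.
\]
\end{itemize}
\end{Theorem}

Adding dummy variables gives the same example in every dimension $n\geq 2$. Thus the existence of a tangent hyperplane in space-time does not imply regularity, even for smooth data.

Lasting singularities were known in other situations. The corners of \cite{ACS2,CS} are already present at the initial time. The branching points constructed by Paiano and Velichkov \cite{PV} bound a mushy region. Smooth radial solutions develop extinction singularities, whose rates were classified by Kriventsov and Weiss \cite{KW}. To our knowledge, Theorems \ref{thm:cubic} and \ref{thm:sharp} are the first examples in which a smooth sharp interface develops a singularity that lasts. Their geometry has a predecessor in obstacle problems: the tangential contact with a fixed boundary \cite{SU}, and the non-Dini branch points of the two-phase membrane problem, which also arise by odd reflection \cite{SUW}.

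Our examples rely on a reflection symmetry. We do not know whether they have analogues for $c^+\ne c^-$, and we do not claim that they are stable under nonsymmetric perturbations.

The main tool for Theorem \ref{thm:flat} is an improvement of flatness in which the fluxes may be arbitrarily small and of arbitrary ratio. The use of profiles with time-dependent slopes comes from \cite{DFS,FGJ}. In place of a Harnack inequality and a compactness argument, we solve the linearized problem in a long thin slab, where the initial and lateral data have exponentially small influence, and use the solution as a barrier.

\smallskip
\noindent\textbf{Plan of the paper.} Section \ref{sec:mot} explains the origin of the logarithm, and Section \ref{sec:pre} contains the definitions. The improvement of flatness is proved in Section \ref{sec:imp}, and Theorem \ref{thm:flat} in Section \ref{sec:flat}. Sections \ref{sec:cubic} and \ref{sec:sharp} construct the examples.

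\section{Motivation of the results}\label{sec:mot}

This section is formal and is not used in the proofs. Consider a planar front with fluxes $a^\pm(t)$, and set $A=a^++a^-$. At small scales the temperature is nearly harmonic in each phase. The transmission problem of \cite{FGJ} for a small displacement $w$ of the front then reduces to
\[
\p_tw+A(t)\,(-\Delta_{x'})^{1/2}w=\text{smooth forcing}.
\]
In the clock $d\tau=A\,dt$, neither the size nor the ratio of the fluxes appears.

Suppose that at scale $r$ the front lies in a slab of width $\eps(r)r$, and that the flux is $A(r)$. Whatever lies inside the slab is swept away in a time $\eps r/A$. Flatness in a cylinder of height $r$ should therefore give regularity if $\eps\ll A$. On the other hand, the flux can degenerate only at the rate
\[
A(r)\gtrsim\exp\Big(-C\int_r^1\eps(s)\,\frac{ds}s\Big).
\]
For $\eps(r)=\eps_0/|\log r|$ this gives $A\gtrsim|\log r|^{-C\eps_0}\gg\eps$, provided $\eps_0$ is small.

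In the examples, two advancing fronts consume two thin films, one of ice and one of water. By symmetry the films end at the same moving point. Since this point has finite positive speed, $\eps\approx A$. The films screen the flux at the rate $r\,dA/dr\approx\eps A$. Hence $\eps\approx A\approx1/|\log r|$.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $x=(x',x_n)$, $Q'_L=(-L,L)^{n-1}$ and $P_r(y,s)=B_r(y)\times(s-r^2,s]$, with $P_r=P_r(0,0)$. A dot denotes $d/dt$. We set $F=\|f\|_{L^\infty}$ and denote the enthalpy by $e=c^+u^+-c^-u^-+\chi$. Universal constants depend only on $n$ and $c^\pm$.

\subsection{Weak solutions}
A weak solution is a pair $(u,\chi)$, with $u$ continuous and $\nabla u\in L^2_{\rm loc}$, that satisfies \eqref{stefan} in distributions. Continuity is automatic for bounded solutions \cite{CE,DB}. The enthalpy is weakly continuous in time. Sub- and supersolutions are defined by the corresponding inequalities.

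We use the following classical facts; see \cite{Fr,KP}. The Dirichlet problem has a unique weak solution, which is the limit of the solutions with smoothed enthalpy. If a subsolution and a supersolution have ordered enthalpies at the initial time and ordered temperatures on the lateral boundary of a cylinder, then their enthalpies and temperatures are ordered inside. By cutting into short time intervals, comparison also holds in a continuously moving domain when the temperatures are strictly ordered on the parabolic boundary.

A piecewise smooth function $U$ with a $C^1$ interface is a supersolution if $c^\pm U_t-\Delta U\ge F$ in $\{\pm U>0\}$ and the set $\{U>0\}$ expands with normal speed at least $|\nabla U^+|-|\nabla U^-|$. The symmetric statement holds for subsolutions.

\subsection{Regular points and flat solutions}

\begin{Definition}\label{def:reg}
A zero of $u$ is \emph{regular} if, near it, $\{u=0\}$ is a $C^1$ space-time graph in a spatial direction, of class $C^{1,\beta}$ in space for some $\beta>0$, and the following holds. Locally uniformly with respect to $q=(y,s)$ on the graph,
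\begin{equation}\label{expansion}
u=\alpha^+\ell^+-\alpha^-\ell^-+o(|x-y|+|t-s|),\qquad \ell=(x-y)\cdot\nu+(\alpha^+-\alpha^-)(t-s),
\end{equation}
where $\alpha^\pm>0$ and the unit vector $\nu$ are continuous functions of $q$.
\end{Definition}

Let $f=0$. By comparison, weak solutions are viscosity solutions in the sense of \cite{ACS2}. The main theorem of \cite{ACS2} states that if the free boundary is a Lipschitz graph and the averages of $|u|$ over balls $B_r$ centered on it are at least $cr$, then $u$ is a classical solution, $C^1$ up to the free boundary from both sides. By \cite{Koch}, such nondegenerate classical solutions have $C^\infty$ free boundaries. Hence, for $f=0$, the free boundary is $C^\infty$ near every regular point.

\begin{Definition}\label{def:flat}
We say that $u$ is \emph{$\eps$-flat at $(y,s)$ at scale $r$} if there are a unit vector $\nu$, a compact interval $I\ni s$ and positive Lipschitz functions $a^\pm$ on $I$ as follows. With
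\[
A=a^++a^-,\qquad\tau(t)=\int_s^tA,\qquad y(t)=y+\nu\int_s^t(a^--a^+),
\]
we have $\tau(I)=[-r,r]$,
\begin{equation}\label{F2}
rA\le\eps^2,\qquad rF\le\eps^2a^\pm,\qquad r^2|\dot a^\pm|\le\eps a^\pm\qquad\text{on }I,
\end{equation}
and
\begin{equation}\label{F3}
\Big|\frac{u^+}{a^+}-\frac{u^-}{a^-}-(x-y(t))\cdot\nu\Big|\le\eps r\qquad\text{for }t\in I,\ x\in B_r(y(t)).
\end{equation}
\end{Definition}

Both the equation and this notion are invariant under $u\mapsto u(\lambda x,\lambda^2t)$, with $f$ multiplied by $\lambda^2$ and $r$ divided by $\lambda$.

\section{Improvement of flatness}\label{sec:imp}

\begin{Proposition}\label{prop:imp}
There are universal constants $\theta,\bar\eps\in(0,1/2)$ and $C$ such that the following holds. If $u(p)=0$ and $u$ is $\eps$-flat at $p$ at scale $r$, with $\eps\le\bar\eps$, then $u$ is $\eps/2$-flat at $p$ at scale $\theta r$. The new data satisfy $\tilde I\subset I$, $|\tilde\nu-\nu|\le C\eps$ and $|\tilde a^\pm/a^\pm-1|\le C\eps$.
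\end{Proposition}

\begin{proof}
Let $L\ge2$ be a large constant, fixed in Step 4. Until then, constants $C$ are independent of $L$, while the symbol $O_L$ allows dependence on $L$. We may assume $p=0$, $\nu=e_n$ and $r=2nL$. Set $\eta=\eps r$, which we take small depending on $L$. Let
\[
b(t)=\int_0^t(a^--a^+),\qquad z=x_n-b(t),\qquad \mathcal L^\pm=c^\pm(\p_t-\dot b\,\p_z)-\Delta .
\]
We work in the coordinates $(x',z,t)$, in which $\mathcal L^\pm$ are the heat operators of the two phases. By \eqref{F2} and \eqref{F3},
\begin{equation}\label{small}
A,\ |\dot b|,\ |\ddot b|\le\eta^2,\qquad F\le\eta^2a^\pm,\qquad|\dot a^\pm|\le\eta a^\pm,\qquad \frac{u^+}{a^+}-\frac{u^-}{a^-}=z+\eta d,\quad|d|\le1 .
\end{equation}

\step{Step 1: The far field.}
Let $v^\pm$ solve $\mathcal L^\pm v^\pm=0$ in $Q'_{L+2}\times\{0<\pm z<1\}\times I$, with $v^\pm=|z|\,u(x',\pm1,t)$ on the parabolic boundary. Write
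\[
v^\pm=a^\pm(z+\eta G^\pm).
\]
Then $G^\pm=0$ on $\{z=0\}$, $G^\pm=d$ on $\{z=\pm1\}$, and $|G^\pm|\le1$ on the parabolic boundary. By \eqref{small}, for $C$ large, the functions $a^\pm(z+C\eta(2-z^2))$ and $a^\pm(z-C\eta(2-z^2))$ are super- and subsolutions for $\mathcal L^\pm$. Hence $|G^\pm|\le C$.

Fix $t_1$ with $|\tau(t_1)|\le L$. On $[t_1-1,t_1]\subset I$, the function $v^\pm-a^\pm(t_1)z$ is bounded by $C\eta a^\pm(t_1)$ and vanishes on $\{z=0\}$. Its image under $\mathcal L^\pm$ is $c^\pm a^\pm(t_1)\dot b$. We apply the local Schauder estimates of order $3+\alpha$ \cite[Chapter IV]{Lie} to this function and to its $x'$-derivatives. It follows that
\begin{equation}\label{Gbounds}
G^\pm,\ \nabla G^\pm,\ D^2G^\pm,\ \p_tG^\pm,\ \p_t\nabla G^\pm\ \text{ and their $x'$-derivatives are bounded}
\end{equation}
for $x'\in Q'_{L+1}$, $0\le\pm z\le7/8$, $|\tau|\le L$. The bounds depend on the order of differentiation, but not on $L$ or $\eta$.

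\step{Step 2: The linearized problem.}
Define
\[
g=\frac{a^+G_z^+-a^-G_z^-}{A}\Big|_{z=0},
\]
regarded as a function of $(x',\tau)$. Let $\omega\in C_c^\infty(Q'_{L+1})$ equal $1$ on $Q'_L$, with derivatives bounded independently of $L$. For $0\le\zeta\le1$ and $|\tau|\le L$, define $\Phi(x',\zeta,\tau)$ by its Fourier transform in $x'$:
\[
\hat\Phi(\xi,\zeta,\tau)=\frac{\sinh(|\xi|(1-\zeta))}{\sinh|\xi|}\int_{-L}^\tau e^{-(\tau-s)|\xi|\coth|\xi|}\,\widehat{\omega g}(\xi,s)\,ds .
\]
Then $\Phi$ is harmonic in $(x',\zeta)$, vanishes on $\{\zeta=1\}$, and satisfies
\begin{equation}\label{Phi}
\Phi_\tau-\Phi_\zeta=g\qquad\text{on }Q'_L\times\{\zeta=0\}.
\end{equation}
We have $|\xi|\coth|\xi|\ge1$, and $|\widehat{\omega g}|\le C_kL^{n-1}(1+|\xi|)^{-k}$ for all $k$ by \eqref{Gbounds}. So $\Phi$, $\Phi_\tau$ and their spatial derivatives up to order two are bounded by $M:=CL^{n-1}$. We enlarge $C$ so that also $1+|G^\pm|+|\Phi|<M$.

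To dominate the initial and lateral data we use
\[
E=2Me^{-(\tau+L)/2}\Big(1-\frac{|\zeta|}2\Big)+2M\cos\zeta\sum_{i<n}\frac{\cosh x_i}{\cosh L}+e^{-L}(3-|\zeta|-\zeta^2),\qquad|\zeta|\le1 .
\]
This function is positive, and $E\ge M$ when $\tau=-L$ or $x'\in\p Q'_L$. Moreover,
\begin{equation}\label{E}
\Delta E=-2e^{-L}\ \text{ for }\zeta\ne0,\qquad E_\tau-E_\zeta=e^{-L}\ \text{ at }\zeta=0^+ .
\end{equation}

\step{Step 3: Barriers.}
Let $\kappa(z)\in[0,1]$ be a smooth cutoff, equal to $1$ for $|z|\le1/2$ and to $0$ for $|z|\ge3/4$. For $\sigma\in\{1,-1\}$, set
\[
D=\Phi(x',|\zeta|,\tau)+\sigma E,\qquad w=D|_{\zeta=0},\qquad\zeta=z+\eta\kappa(z)w(x',\tau).
\]
In the region $\Omega=\{x'\in Q'_L,\ |z|<1,\ |\tau|<L\}$, define
\[
U_\sigma=a^\pm(t)\big[z+\eta(G^\pm+D)(x',\zeta,t)\big]\qquad\text{where }\pm\zeta\ge0 .
\]
For $|z|\le1/2$ the bracket equals $\zeta(1+O_L(\eta))$, and elsewhere it is $z+O_L(\eta)$. So $U_\sigma$ is continuous, has the sign of $\zeta$, and its interface is $\{z=-\eta w\}$.

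To check the equation in the phases, write
\[
U_\sigma=v^\pm(x',\zeta,t)+\eta a^\pm\big(D(x',\zeta,\tau)-\kappa w\big).
\]
Where $|z|\ge3/4$, the first term is annihilated by $\mathcal L^\pm$. Elsewhere, \eqref{Gbounds} gives $v^\pm_\zeta=a^\pm(1+O(\eta))$ and $D^2v^\pm=O(\eta a^\pm)$. By the chain rule,
\[
\mathcal L^\pm\big[v^\pm(x',\zeta,t)\big]=\eta a^\pm\mathcal L^\pm(\kappa w)+O_L(\eta^2a^\pm).
\]
In the second term, the factors $\dot\tau=A$, $\dot b$ and $\dot a^\pm/a^\pm$ are $O(\eta)$. The contributions of $\kappa w$ cancel, and we obtain
\[
\mathcal L^\pm U_\sigma=\eta a^\pm\big(-\Delta D+O_L(\eta)\big)=\eta a^\pm\big(2\sigma e^{-L}+O_L(\eta)\big).
\]
Hence $\sigma\mathcal L^\pm U_\sigma\ge\eta^2a^\pm\ge F$ for small $\eta$.

On the interface, the positive phase expands with normal speed $a^+-a^-+\eta Aw_\tau+O_L(\eta^2A)$, while
\[
|\nabla U_\sigma^\pm|=a^\pm\big(1+\eta G^\pm_z\pm\eta D_\zeta(0^+)+O_L(\eta^2)\big).
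\]
By \eqref{Phi} and \eqref{E}, the speed minus $|\nabla U_\sigma^+|-|\nabla U_\sigma^-|$ equals
\[
\eta A\big(w_\tau-D_\zeta(0^+)-g+O_L(\eta)\big)=\eta A\big(\sigma e^{-L}+O_L(\eta)\big).
\]
Thus $U_1$ is a supersolution and $U_{-1}$ is a subsolution.

On $\{|z|=1\}$ we have $G^\pm+D=d+\sigma E$. On the rest of the parabolic boundary of $\Omega$ we have $\sigma(G^\pm+D)>1\geq|d|$. So $U_{-1}<u<U_1$ on the parabolic boundary, and $U_{-1}\le u\le U_1$ in $\Omega$.

Set $\Psi=G^\pm(x',z,t)+\Phi(x',|z|,\tau)$ for $\pm z\ge0$. This function is Lipschitz across $\{z=0\}$, and $\zeta-z=O_L(\eta)$. Therefore
\begin{equation}\label{approx}
|d-\Psi|\le CMe^{-L/2}+O_L(\eta)\qquad\text{for }|(x',z)|\le1/2,\ |\tau|\le1 .
\end{equation}

\step{Step 4: The new profile.}
Let $\vartheta=L^{-n-1}$ and
\[
\psi(t)=\Phi(0,0,\tau(t)),\qquad q=\nabla_{x'}\Phi(0,0,0),\qquad k^\pm(t)=G^\pm_z(0,0,t)\pm\Phi_\zeta(0,0,\tau(t)).
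\]
For $|(x',z)|\le2\vartheta$, $|\tau|\le2\vartheta$ and $\pm z\geq0$, Taylor's formula and \eqref{approx} give
\begin{equation}\label{taylor}
|d-\psi-q\cdot x'-k^\pm z|\le C\mathcal E,\qquad\mathcal E:=M\vartheta^2+Me^{-L/2}+O_L(\eta).
\end{equation}
Since $u(0,0)=0$, we have $|\psi(0)|\le C\mathcal E$. Define
\[
\tilde a^\pm=a^\pm(1+\eta k^\pm),\qquad\tilde\nu=\frac{(\eta q,1)}{\sqrt{1+\eta^2|q|^2}} .
\]
By \eqref{Phi}, $a^+k^+-a^-k^-=A(g+\Phi_\zeta)=\dot\psi$. Consequently,
\[
\tilde b(t):=\int_0^t(\tilde a^--\tilde a^+)=b(t)-\eta(\psi(t)-\psi(0)).
\]
The signs of $u$ and $z$ can differ only where $|z|\le\eta$. So \eqref{taylor} yields
\[
\Big|\frac{u^+}{\tilde a^+}-\frac{u^-}{\tilde a^-}-(x-\tilde b(t)\tilde\nu)\cdot\tilde\nu\Big|\le C\eta\,\mathcal E .
\]
This holds for $x\in B_\vartheta(\tilde b(t)\tilde\nu)$ and $|\tilde\tau|\le\vartheta$, because $\tilde\tau=(1+O_L(\eta))\tau$ and $\tilde b\tilde\nu-be_n=O_L(\eta)$. Recalling $\eta=2nL\eps$, we find
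\[
\frac{C\eta\,\mathcal E}{\eps\vartheta}\le C\big(L^{-1}+L^{2n+1}e^{-L/2}\big)+O_L(\eta).
\]
We fix $L$ large, and then $\bar\eps$ small, so that this is at most $1/2$. This is \eqref{F3} at the scale $\vartheta=\theta r$, with $\theta=\vartheta/(2nL)$.

The first two conditions in \eqref{F2} hold with $\eps/2$ because $\theta\le1/8$. For the third, $|\dot k^\pm|\le C+AM\le C$, so $\vartheta^2|\dot{\tilde a}^\pm|\le CL\vartheta^2\eps\,\tilde a^\pm\le\eps\tilde a^\pm/2$ for $L$ large.
\end{proof}

\begin{Theorem}\label{thm:epsreg}
There is a universal $\eps_1>0$ such that, if $u(p)=0$ and $u$ is $\eps$-flat at $p$ at some scale with $\eps\le\eps_1$, then $p$ is regular.
\end{Theorem}

\begin{proof}
Let $r$ be the scale. At every zero $q=(y,s)$ near $p$, the solution is $4\eps$-flat at scale $r/2$, with the same $\nu$ and $a^\pm$. Iterating Proposition \ref{prop:imp} at $q$, we obtain data $\nu_k,a_k^\pm,I_k$ with flatness $4\eps2^{-k}$ at the scales $r_k=\theta^kr/2$. They satisfy
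\[
|\nu_{k+1}-\nu_k|+|a^\pm_{k+1}/a_k^\pm-1|\le C\eps2^{-k}.
\]
In particular, all $a_k^\pm$ lie between two positive constants independent of $k$ and $q$. Both endpoints of $I_k$ are therefore at distance comparable to $r_k$ from $s$.

Set $\nu(q)=\lim\nu_k$ and $\alpha^\pm(q)=\lim a_k^\pm(s)$. For $k\le j$,
\[
\sup_{I_j}|a_j^\pm-\alpha^\pm(q)|\le C2^{-k}+\operatorname{Lip}(a_k^\pm)\,|I_j| .
\]
By \eqref{F2}, $\operatorname{Lip}(a_k^\pm)$ is bounded independently of $q$. So the left side tends to $0$ as $j\to\infty$, uniformly in $q$. Now \eqref{F3} gives \eqref{expansion}, uniformly in $q$. At time $t=s$, the error in \eqref{expansion} is $O(|x-y|^{1+\beta})$, where $\theta^\beta=1/2$.

Up to a dimensional factor, $\pm\alpha^\pm(q)\nu(q)$ is the uniform limit, as $\lambda\to0$, of the continuous functions $q\mapsto\lambda^{-n-2}\int_{B_\lambda}u^\pm(y+x,s)\,x\,dx$. Hence $\alpha^\pm$ and $\nu$ are continuous in $q$.

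Finally, $|\nu(q)-\nu|\le C\eps\le1/2$. Along a line parallel to $\nu$, the function $u$ therefore passes from negative to positive values at each zero near $p$. So the zero set is a continuous graph in the direction $\nu$. By \eqref{expansion}, this graph is $C^1$ in space-time and $C^{1,\beta}$ in space.
\end{proof}

\section{Proof of Theorem \ref{thm:flat}: Regularity of flat points}\label{sec:flat}

Assume \eqref{H} with $\nu=e_n$. Then $u(0,0)=0$. We set $\ell=x_n-Vt$.

\begin{Lemma}\label{lm:hopf}
If $f\equiv0$, then \eqref{N} holds.
\end{Lemma}

\begin{proof}
For $t\le0$, let $Y=x-Vte_n$ and $\varphi=Y_n-\delta|Y|+\delta t$, where $\delta=1/(16n)$. By \eqref{H}, near the origin the set $\{\varphi\ge0\}\setminus\{0\}$ lies in $\{u>0\}$. In $\{\varphi>0\}$ we have $\varphi\le|Y|$, and so
\[
(c^+\p_t-\Delta)\varphi^{5/4}\le\tfrac54\varphi^{-3/4}\Big(c^+|\varphi_t|\varphi-\tfrac14(1-\delta)^2+\delta(n-1)\Big)<0
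\]
near the origin. The maximum principle gives $u\ge c\varphi^{5/4}$ there. Hence $u(re_n,0)\ge cr^{5/4}$. The negative phase is treated in the same way.
\end{proof}

\begin{Lemma}\label{lm:step}
Let $c\in\{c^+,c^-\}$ and $\eps,\mu\in(0,1/8)$. Let $v\ge0$ be continuous in $P_1$, with $cv_t-\Delta v\le F$. Assume that $v=0$ in $\{x_n<-\eps\}$ and $|cv_t-\Delta v|\le F$ in $\{x_n>\eps\}$. If $|v-\alpha x_n^+|\le m$ in $P_1$, then there is $\tilde\alpha$ with $|\tilde\alpha-\alpha|\le Cm$ and
\[
|v-\tilde\alpha x_n^+|\le C\big(\mu^2m+\eps(|\alpha|+m)+F\big)\qquad\text{in }P_\mu .
\]
\end{Lemma}

\begin{proof}
A standard barrier gives $v\le C(|\alpha|+m+F)(x_n+\eps)^+$ in $P_{3/4}$. This controls $w=v-\alpha x_n^+$ in $\{|x_n|\le\eps\}$. In $P_{3/4}\cap\{x_n>\eps\}$, let $w_1$ solve $c\,\p_tw_1=\Delta w_1$, with $w_1=0$ on $\{x_n=\eps\}$ and $w_1=w$ on the rest of the parabolic boundary. Then
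\[
|w_1|\le m,\qquad|w-w_1|\le C\big(\eps(|\alpha|+m)+F\big).
\]
By boundary regularity, $w_1=k(x_n-\eps)+O(\mu^2m)$ in $P_\mu\cap\{x_n>\eps\}$, with $|k|\le Cm$. Take $\tilde\alpha=\alpha+k$.
\end{proof}

Fix $\mu$ universal with $C\mu\le\mu^{2/3}/3$, where $C$ is the constant in Lemma \ref{lm:step}. Set $r_k=\mu^k$ and $T_k=r_k/(1+|V|)$.

\begin{Lemma}\label{lm:log}
Let $\eps_0$ be small and universal, and assume \eqref{H} and \eqref{N}. There is $\Lambda$, depending on $u$, such that for all large $N$ and all $|s|\le T_N$ there are numbers $\alpha^\pm(s)\in[\Lambda^{-1}N^{-1/4},\Lambda N^{1/4}]$ with
\[
\big|u^\pm(x,s)-\alpha^\pm(s)(x_n-Vs)^\pm\big|\le\Lambda\,\alpha^\pm(s)\,\frac{r_N}N\qquad\text{in }B_{r_N}(Vse_n).
\]
\end{Lemma}

\begin{proof}
We treat $v=u^+$, which satisfies $c^+v_t-\Delta v\le F$. Let $k$ be large and $|s|\le T_k$. In $P_{r_k}(Vse_n,s)$ we have $\rho\le3r_k$ and $|\ell-(x_n-Vs)|\le|V|r_k^2$. By \eqref{H}, after rescaling this cylinder to $P_1$, Lemma \ref{lm:step} applies with $\eps=C\eps_0/k$. Consider the statement
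\begin{equation}\label{Sk}
|v-\alpha_k(x_n-Vs)^+|\le m_kr_k\ \text{ in }P_{r_k}(Vse_n,s),\qquad m_k\ge C_1Fr_k,\quad m_k>0 .
\end{equation}
For $C_1$ large and universal, Lemma \ref{lm:step} shows that \eqref{Sk} passes from $k$ to $k+1$, with
\begin{equation}\label{rec}
m_{k+1}=\mu^{2/3}m_k+\frac{C\eps_0}k|\alpha_k|,\qquad|\alpha_{k+1}-\alpha_k|\le Cm_k .
\end{equation}
Since $v\ge0$, we always have $\alpha_k\ge-m_k$.

First take $s=0$, and start at a large index with $\alpha_k=0$ and $m_k$ large. Let $\delta>0$ be small and universal. We claim that $m_{k_1}\le\delta\alpha_{k_1}$ for arbitrarily large $k_1$. Otherwise $|\alpha_k|\le m_k/\delta$ for all large $k$, and \eqref{rec} gives $m_{k+1}\le\mu^{3/5}m_k$ eventually. Then $\sup_{B_r}v(\cdot,0)=O(r^{8/5})$, contradicting \eqref{N}.

Fix such a large $k_1$. By continuity, \eqref{Sk} holds at $k=k_1$ for all small $|s|$, with the same $\alpha_{k_1}$ and with $m_{k_1}$ doubled. For $|s|\le T_N$ and $N$ large, we iterate from $k_1$ to $N$. As long as $q_k=m_k/\alpha_k\le2\delta$, \eqref{rec} gives
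\[
q_{k+1}\le\mu^{1/2}q_k+C\eps_0/k,\qquad|\log(\alpha_{k+1}/\alpha_k)|\le Cq_k .
\]
Since $k_1$ is large, the bound $q_k\le2\delta$ persists. Therefore
\[
q_k\le\frac{C\eps_0}k+2\delta\mu^{(k-k_1)/2},\qquad|\log(\alpha_N/\alpha_{k_1})|\le C_2\eps_0\log N+C,
\]
with $C_2$ universal. It suffices to take $\eps_0\le1/(4C_2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
By Lemma \ref{lm:hopf}, condition \eqref{N} holds in all cases. Let $\eta=N^{-1/2}$ and $r=\eta r_N$, so that $r$ is exponentially small in $N$. Below, constants may depend on $u$, $V$ and $F$, but not on $N$. We show that $u$ is $C\eta$-flat at the origin at scale $r$. For $N$ large, Theorem \ref{thm:epsreg} then concludes the proof.

Take $\varphi\in C_c^\infty(B_1\cap\{x_n>1/4\})$ with $\varphi\ge0$ and $\int x_n\varphi=1$. For $|t|\le T_N$, define
\[
a^\pm(t)=r^{-n-1}\int u^\pm(x,t)\,\varphi\Big(\pm\frac{x-Vte_n}r\Big)dx .
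\]
By Lemma \ref{lm:log}, $a^\pm=(1+O(\eta))\alpha^\pm$, and
\begin{equation}\label{close}
|u^\pm-a^\pm\ell^\pm|\le C\eta r\,a^\pm\qquad\text{in }B_{2r}(Vte_n).
\end{equation}
On the support of the test function, $u^\pm$ solves a heat equation with bounded source. Linear functions integrate to zero against $\Delta\varphi$. Hence
\[
r^2|\dot a^\pm|\le C(\eta+r)a^\pm+CFr\le C\eta a^\pm .
\]
The other two conditions in \eqref{F2} hold because $cN^{-1/4}\le a^\pm\le CN^{1/4}$. The interval $I=\{|\tau|\le r\}$ has length at most $CrN^{1/4}=Cr_NN^{-1/4}$, so it is contained in $[-T_N,T_N]$.

By \eqref{close}, to obtain \eqref{F3} it remains to show that $b(t)=\int_0^t(a^--a^+)$ satisfies $|b(t)-Vt|\le C\eta r$ on $I$. We test the equation with $\zeta=\varphi_1(x'/r)\varphi_2(\ell/r)$. Here $\varphi_1,\varphi_2$ are smooth and supported in balls of radius $1/2$, $\int\varphi_1=1$, and $\varphi_2=1$ on $[-1/4,1/4]$. By \eqref{close}, $\chi=\one_{\{\ell>0\}}$ outside $\{|\ell|\le C\eta r\}$. Therefore $\int e\zeta\,dx$ is constant in time up to an error $O(\eta r^n)$, while
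\[
\frac d{dt}\int e\zeta=\int(u\Delta\zeta-Ve\,\p_n\zeta+f\zeta)=r^{n-1}\big(a^+-a^-+V+O(\eta A)\big).
\]
Integrating in time and using $\int_IA=2r$, we get $|b(t)-Vt|\le C\eta r$.
\end{proof}

\section{Proof of Theorem \ref{thm:cubic}: Persistent singularities}\label{sec:cubic}

From now on $c^\pm=1$ and $f=0$. The initial temperatures $u_0$ below are nonzero almost everywhere, and the initial enthalpy is $u_0+\one_{\{u_0>0\}}$. The equation is invariant under
\[
(u,\chi)\mapsto(-u,1-\chi)(x',-x_n,t).
\]
By uniqueness, odd data produce odd solutions. These solve the Dirichlet problem in the upper half of the domain, with $u=0$ on $\Pi=\{x_n=0\}$. Let $S_t\subset\Pi$ be the relatively open set of points having a neighborhood in whose upper half $u(\cdot,t)>0$.

\begin{Lemma}\label{lm:top}
Let $u$ be an odd solution whose enthalpy is nondecreasing in time in $\{x_n>0\}$, and let $t>0$.
\begin{itemize}
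\item[(i)] If $u(\cdot,t)\le0$ in an open ball $B\subset\{x_n>0\}$, then $u(\cdot,t)<0$ in $B$. In particular, $\{u(\cdot,t)=0\}$ has empty interior.
\item[(ii)] $\Gamma_t$ is not a topological hypersurface near any point of the relative boundary of $S_t$.
\end{itemize}
\end{Lemma}

\begin{proof}
Both $u$ and $\chi$ are nondecreasing functions of $e$. So $u\le0$ in $B\times(0,t]$, and $u_t-\Delta u=-\chi_t\le0$. If $u(\cdot,t)$ vanished at a point of $B$, the strong maximum principle would give $u\equiv0$ in $B\times(0,t)$. Then $e$ would be constant in time there, with values in $[0,1]$. This contradicts $u_0\ne0$ a.e., and proves (i).

By (i) and oddness, $\Pi\subset\Gamma_t$. Suppose that $\Gamma_t$ is a topological hypersurface near $x_0\in\p S_t$. By invariance of domain, it coincides with $\Pi$ in a small ball around $x_0$. The upper half of this ball is connected, misses $\Gamma_t$, and meets $\{u(\cdot,t)>0\}$. Hence $u(\cdot,t)>0$ throughout it. Thus $x_0\in S_t$, a contradiction.
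\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
We work in the upper half ball. There $\Delta g=6x_n\ge0$, so $g$ is a stationary subsolution. By comparison, first with $g$ and then between time translates, $e$ is nondecreasing in time. The harmonic function with boundary values $g$ is
\[
H=g+\frac{3x_n(1-|x|^2)}{n+2}=x_n\Big(x_n^2+\frac{2-3|x|^2}{n+2}\Big).
\]
It is a stationary solution, so $g\le u\le H$. Hence $S_t\subset\{|x'|^2\le2/3\}$.

Consider the Duvaut transform $W=\int_0^tu\,ds$. It equals $tg$ on the boundary, and
\[
\Delta W=e(t)-e(0)\le1+H-g\le2 .
\]
The maximum principle gives $W\ge tH-x_n(1-x_n)$. By monotonicity in time, for $t\ge n+2$,
\[
u(x,t)\ge\frac Wt\ge H-\frac{x_n}t\ge x_n\,\frac{1-3|x|^2}{n+2}.
\]
So $S_t\supset\{|x'|^2<1/3\}$. Since $u$ is radial in $x'$, the boundary of $S_t$ contains a sphere with radius in $[\sqrt{1/3},\sqrt{2/3}]$. Lemma \ref{lm:top} applies to it.

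The map $(x',t)\mapsto(x'/|x'|,t)$ is Lipschitz for the parabolic distance. It sends the union of these spheres onto $\mathbb S^{n-2}\times[n+2,\infty)$, which has parabolic dimension $n$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}: Flat singular points}\label{sec:sharp}

\subsection{Construction of the solution}
We write $(x,y)$ for the space variables, with $x\in\R/2\pi\mathbb Z$. Let $\delta\in(0,1/2)$ be small, and set
\[
\phi=y+(y^3-y)(3-\cos x),\qquad u_0=\delta\phi^+-\delta^2\phi^-\quad\text{for }0\le y\le1 .
\]
Extend $u_0$ as an odd function of $y$. Let $u$ be the solution with this initial temperature and with $u=\pm\delta$ on $\{y=\pm1\}$. The initial free boundary consists of the line $y=0$ and the curves $y=\pm h_0(x)$, where
\[
h_0^2=1-\frac1{3-\cos x}.
\]
From here on we work in $\{y>0\}$. There
\begin{equation}\label{phi}
-3y\le\phi\le y,\qquad|\phi_x|\le y,\qquad\Delta\phi\ge11y,\qquad\phi_y\ge2\ \text{ on }\{y=h_0\}.
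\end{equation}

\begin{Lemma}\label{lm:mono}
The following hold.
\begin{itemize}
\item[(a)] $e(x,y,t+s)\ge e(x+\sigma\delta s,y,t)$ for $s\ge0$ and $|\sigma|\le1$.
\item[(b)] $-3\delta^2y\le u\le\delta y$.
\item[(c)] $u$ is even in $x$, and nonincreasing in $x\in[0,\pi]$.
\item[(d)] $u/y$ is nondecreasing in $y$.
\end{itemize}
\end{Lemma}

\begin{proof}
By \eqref{phi}, $u_0(x+\sigma\delta t,y)$ is subcaloric in each phase. Its interface moves with speed at most $\delta\le(\delta-\delta^2)|\nabla\phi|$. So it is a subsolution, which gives (a) for $t=0$. Comparison between translates gives (a) in general. Then $u\ge u_0$, and comparison with the solution $\delta y$ completes (b).

Evenness follows from uniqueness. For $\lambda\in(0,\pi)$, compare $u(x,y,t)$ with $u(2\lambda-x,y,t)$ in $\{\lambda-\pi<x<\lambda\}$. They agree on the lateral boundary. They are ordered initially, since $\cos x\ge\cos(2\lambda-x)$ there. This proves (c).

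It suffices to prove (d) for the solutions $v$ of $\beta(v)_t=\Delta v$ with the same data. Here $\beta$ is a smooth approximation of $s+\one_{\{s>0\}}$ with $\beta'\ge1$ and $s\beta''(s)\le0$. Such $v$ is smooth up to the boundary for $t>0$, and tends to $u_0$ in $H^1$ as $t\to0$. Moreover $v\le\delta y$, and $v_t\ge0$ because $u_0$ is subharmonic. The function $\psi=yv_y-v$ satisfies
\[
\p_t(\beta'(v)\psi)-\Delta\psi+\frac2y\psi_y=-v\beta''(v)v_t\ge0 .
\]
It is nonnegative at $t=0$ and vanishes on $\{y=0\}$. It is nonnegative on $\{y=1\}$ because $v\le\delta y$, with equality there. Kato's inequality gives
\[
\p_t(\beta'(v)\psi^-)\le\Delta\psi^--\frac2y\p_y\psi^- .
\]
Multiplying by $y$ and integrating, we see that $\int y\beta'(v)\psi^-$ is nonincreasing in time. Hence $\psi\ge0$.
\end{proof}

By (d), there is a function $h$ with $0\le h\le h_0$ such that $u(x,y,t)>0$ exactly when $y>h(x,t)$. By (a) and (c), $h$ is even, nondecreasing in $x\in[0,\pi]$, and
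\begin{equation}\label{cone}
h(x,t+s)\le h(x+\sigma\delta s,t)\qquad\text{for }s\ge0,\ |\sigma|\le1 .
\end{equation}
By Lemma \ref{lm:top}(i), $\chi(\cdot,t)=\one_{\{y>h\}}$ almost everywhere. Being monotone and weakly continuous in time, $\chi$ is continuous in time with values in $L^1$. Define
\[
T_1=\inf\{t:h(0,t)=0\},\qquad T_2=\inf\{t:h(\pi,t)=0\}.
\]

\begin{Lemma}
If $\delta$ is small, then $T_1<T_2<\infty$.
\end{Lemma}

\begin{proof}
For $t<T_1$, let $W=\int_0^tu\,ds$. Then $W=0$ on $\{y=0\}$, $W=\delta t$ on $\{y=1\}$, and
\[
\Delta W=\chi(t)-\chi(0)+O(\delta),\qquad\Delta W\le3 .
\]
Since $u\le0$ near $\{y=0\}$ up to time $t$, (b) gives $-3\delta^2t\le W_y(x,0)\le0$. Green's formula with $1-y$ yields
\[
2\pi\delta t\le\iint(1-y)\Delta W\le3\pi .
\]
So $T_1\le2/\delta$, and $T_2<\infty$ by \eqref{cone}. Green's formula with the harmonic function $\zeta=\cos x\,\sinh(1-y)$ yields
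\[
\Big|\iint\zeta\,\Delta W\Big|\le C\delta^2t\le C\delta .
\]
If $T_1=T_2$, then $\chi(T_1)\equiv1$. Letting $t\uparrow T_1$, we get
\[
\Big|\int_0^{2\pi}\cos x\,\big(\cosh1-\cosh(1-h_0(x))\big)dx\Big|\le C\delta .
\]
The left side is independent of $\delta$. It is nonzero, since $h_0$ is a strictly decreasing function of $\cos x$. This is impossible for small $\delta$.
\end{proof}

Fix such a $\delta$. For $t\in J=(T_1,T_2)$, set
\[
X(t)=\sup\{x\in[0,\pi]:h(x,t)=0\}.
\]
By \eqref{cone}, $0<X(t)<\pi$ and $X(t+s)\ge X(t)+\delta s$ for $s\geq0$ with $t+s\in J$. We have $h=0$ on $[0,X(t))$ and $h>0$ on $(X(t),\pi]$. Thus $(X(t),0)\in\p S_t$, and Lemma \ref{lm:top}(ii) proves Theorem \ref{thm:sharp}(i).

\subsection{The logarithmic estimate}
The monotone function $X$ is differentiable at almost every $t_0\in J$. Fix such a $t_0$, and move $(X(t_0),0,t_0)$ to the origin. With $S=X'(0)\in[\delta,\infty)$, for small $|t|$ we have
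\begin{equation}\label{speed}
|X(t)|\le2S|t|,\qquad X(t)\ge\delta t\ \text{ if }t\ge0 .
\end{equation}
Near the origin, $h$ is nondecreasing in $x$ and nonincreasing in $t$. Constants may now depend on $\delta$ and $t_0$.

Let $z$ be a point of $\{y=0\}$, and let $B_R^+(z)$ be the upper half disc. For a function $w$ vanishing on $\{y=0\}$, put
\[
\M(w;z,R)=\frac2{\pi R}\int_0^\pi w(z+Re^{i\vartheta})\sin\vartheta\,d\vartheta .
\]
If $\Delta w$ is bounded, Green's formula gives
\begin{equation}\label{green}
w_y(z)=\M(w;z,R)-\frac1\pi\int_{B_R^+(z)}y\big(|p-z|^{-2}-R^{-2}\big)\Delta w(p)\,dp .
\end{equation}
Suppose instead that $w\ge0$ is subharmonic, and let $P\ge w$ be its harmonic replacement in $B_R^+(z)$. Then $\M(P;z,\cdot)$ is constant, so $\M(w;z,\cdot)$ is nondecreasing. By the Poisson formula,
\begin{equation}\label{poisson}
c\,y\,\M(w;z,R)\le P\le C\,y\,\M(w;z,R)\qquad\text{in }B^+_{R/2}(z).
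\end{equation}
This applies to $w=u^+(\cdot,t)$, because $u^+$ is subcaloric and nondecreasing in time.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
\step{Step 1: The flux of the ice is negligible.}
Regard $u^-/y$ as a function of $(x,Y)\in\R\times\R^3$, with $y=|Y|$. It is bounded, and subcaloric off the line $\{Y=0\}$, which is removable. By \eqref{speed}, it vanishes on a fixed fraction of every small backward parabolic cylinder centered at the origin. The weak Harnack inequality shows that its supremum over these cylinders decays like a power of the radius. Since $u^-$ is nonincreasing in time, there is $\gamma\in(0,1)$ such that, for small $R$,
\begin{equation}\label{ice}
u^-\le CR^\gamma y\qquad\text{in }B_R^+(0),\ \text{ for }t\ge-R .
\end{equation}

\step{Step 2: A large flux forces a thick film.}
Fix a small $r>0$, and set
\[
t_1=2r/\delta,\qquad a(R)=\M(u^+(\cdot,t_1);0,R)\le1 .
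\]
Let $c_0=\min\{1/2,1/(8S)\}$, and fix $K\ge8$ with $2/\delta\le c_0K$. Consider $Kr\le R\le R_0$, where $R_0$ is small and independent of $r$. Put $t_2=t_1+c_0R$ and $z=(R,0)$.

By \eqref{speed}, $X(t_2)\le R/2$. So $u\le0$ just above $z$ up to time $t_2$, and $W=\int_{t_1}^{t_2}u\,ds$ satisfies $W_y(z)\le0$. In $B^+_{4R}(z)$,
\[
0\le\Delta W=e(t_2)-e(t_1)\le\one_{\{y\le h(5R,t_1)\}}+Cy .
\]
Since $\int_\R y\,(x^2+y^2)^{-1}dx=\pi$, formula \eqref{green} gives
\[
\M(W;z,4R)\le h(5R,t_1)+CR^2 .
\]
On the other hand, $W\ge c_0R\,u(\cdot,t_1)$. Also $\M(u^+(\cdot,t_1);z,4R)\ge c\,a(R)$ by \eqref{poisson}, because $B_R^+(0)\subset B_{2R}^+(z)$. Together with \eqref{ice}, this gives
\begin{equation}\label{thick}
h(5R,t_1)\ge H_R:=cR\big(a(R)-CR^\gamma\big),
\end{equation}
where we may take $c\le1$, so that $H_R\le R$.

\step{Step 3: A thick film screens the flux.}
Suppose $H_R>0$, and let $P$ be the harmonic replacement of $u^+(\cdot,t_1)$ in $B^+_{16R}(0)$. By \eqref{thick}, $u^+(\cdot,t_1)$ vanishes on the segment $[5R,6R]\times\{H_R\}$. By \eqref{poisson}, the nonnegative superharmonic function $P-u^+(\cdot,t_1)$ is at least $cH_R\,a(16R)$ on this segment.

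In the domain $B_{16R}\cap\{y>H_R\}$, the segment has harmonic measure at least $c$ from each point of $\p B_{8R}\cap\{y\ge2R\}$. So the same lower bound holds on this arc, with a smaller $c$. Hence
\[
a(16R)-a(8R)=\M(P-u^+(\cdot,t_1);0,8R)\ge c\,a(16R)H_R/R .
\]
Since $a$ is nondecreasing,
\[
a(16R)-a(R)\ge c\,a(16R)\big(a(R)-CR^\gamma\big),
\]
and this is trivially true when $H_R\le0$.

Let $R_k=16^{-k}R_0$ and $a_k=a(R_k)$. As long as $R_{k+1}\ge Kr$, either
\[
a_{k+1}\le2CR_{k+1}^\gamma\qquad\text{or}\qquad\frac1{a_{k+1}}\ge\frac1{a_k}+\frac c2 .
\]
By induction, $a_k\le C/(k+1)$ for these indices. Consequently $a(8r)\le C/|\log r|$. By \eqref{poisson}, \eqref{ice} and monotonicity in time,
\begin{equation}\label{flux}
|u|\le\frac{Cy}{|\log r|}\qquad\text{in }B^+_{4r}(0)\times[-r,t_1].
\end{equation}

\step{Step 4: A small flux forces a thin film.}
By \eqref{speed}, $X(t_1)\ge2r$. So the ice present in $\{r<x<2r\}$ at time $-r$ has melted by time $t_1$. Let $W=\int_{-r}^{t_1}u\,ds$. Then $\Delta W\ge0$, and $\Delta W\ge1$ on $(r,2r)\times(0,h(r,-r))$.

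Take a cutoff $\zeta\ge0$, equal to $1$ on $B_{3r}$ and supported in $B_{4r}$, with $|\Delta\zeta|\le Cr^{-2}$. By \eqref{flux},
\[
r\min\{h(r,-r),r\}\le\int_{\{y>0\}}\zeta\,\Delta W=\int_{\{y>0\}}W\Delta\zeta-\int_{\{y=0\}}\zeta\,W_y\le\frac{Cr^2}{|\log r|}.
\]
For small $r$, it follows that
\[
h(x,t)\le h(r,-r)\le\frac{Cr}{|\log r|}\qquad\text{for }|x|,|t|\le r .
\]
Taking $r=\rho$, and using \eqref{flux} and the oddness of $u$, we obtain both assertions in (ii).
\end{proof}

\end{document}
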